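\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\abs}[1]{\left| {#1} \right|}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\def\eps{\varepsilon}
\newtheorem{Th}{Theorem}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem*{Hyp}{Conjecture}

\title{The Burgess exponent for character sums with long additive convolutions of arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
    Annotation.
\end{center}

{\it \small
We prove that the sum of $\chi(a_1+\dots+a_k)$ over arbitrary subsets of $\F_p$ of size $p^{1/4+\delta}$ has cancellation as soon as $k/\log^3p\to\infty$. The exponent $1/4$ cannot be lowered without improving the theorem of Burgess. A fixed power below $\sqrt p$ is reached with $(\log p)^{1+\eps}$ summands, and three summands suffice for sets of size $\sqrt p\exp(-(\log p)^{1/2-\eps})$. The main proof combines an entropy inequality with Lewko's incidence theorem.
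}

\section{Introduction}

Throughout, $p$ is a large prime and $\chi$ is a nontrivial multiplicative character of $\F_p$, with $\chi(0)=0$. We study the sums
\begin{equation}\label{f:sum}
    \sum_{a_1\in A_1,\,\dots,\,a_k\in A_k}\chi(a_1+\dots+a_k)
\end{equation}
over sets $A_i\subset\F_p$ about which nothing is known except their sizes. The central problem of the subject concerns two summands.

\begin{Hyp}[Paley graph]
For every $\delta>0$ there is $\tau>0$ such that, for large $p$ and all $A,B\subset\F_p$ with $|A|,|B|>p^\delta$,
$$\Big|\sum_{a\in A,\,b\in B}\chi(a+b)\Big|<p^{-\tau}|A||B|\,.$$
\end{Hyp}

Karatsuba proved this when one of the sets has more than $p^{1/2+\delta}$ elements, see \cite{Kar}. Below the square root, Cochrane \cite{Cochrane}, developing the method of Hanson and Petridis \cite{HP}, recently showed that the modulus of the sum is strictly less than $|A||B|$ if $|A|,|B|\ge10p^{2/5}$. This does not give a bound $o(|A||B|)$.

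Cancellation for smaller sets is known under hypotheses of small doubling, such as $|A+A|\le K|A|$. Chang \cite{Chang} reached the exponent $4/9$ in this way. With conditions on both sets, Shkredov and Volostnov \cite{SV} obtained $12/31$ and Volostnov \cite{Volostnov} obtained $1/3$. Schoen and Shkredov \cite{SS} allowed $\log K$ to be as large as $c(\delta)(\log p)^{1/5}$. For arbitrary sets, Hanson \cite{Hanson} found that a third summand helps.

\begin{Th}[Hanson]\label{t:Hanson}
Fix $\zeta>0$. If $|A|,|B|,|C|\ge\zeta\sqrt p$, then
$$\sum_{a\in A,\,b\in B,\,c\in C}\chi(a+b+c)=o_\zeta(|A||B||C|)\,.$$
\end{Th}

It is natural to ask how far below $\sqrt p$ further summands can take us. One may try to apply the results on small doubling to one of the sumsets $A,2A,4A,\dots$, but the pigeonhole principle gives only $K=p^{O(1/\log k)}$. To enter the range of \cite{SS} one would need $\log k\gg(\log p)^{4/5}$. We show that a power of $\log p$ is enough, and that the exponent can be taken all the way down to $1/4$.

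\begin{Th}[Main result]\label{t:main}
Let $0<\delta\le1/4$ and $1\le k\le p^{\delta/20}$. Let $A_1,\dots,A_k\subset\F_p$ be arbitrary sets with
$$|A_i|>p^{\frac14+\delta}\,,$$
and let $\alpha_i:A_i\to\mathbb C$ satisfy $|\alpha_i|\le1$. Then
$$
\Big|\sum_{a_1\in A_1,\dots,a_k\in A_k}\alpha_1(a_1)\cdots\alpha_k(a_k)\,\chi(a_1+\dots+a_k)\Big|
\ll_\delta\Big(\frac{\log^3p}{k}\Big)^{\delta/128}\prod_{i=1}^k|A_i|\,.
$$
\end{Th}

For larger $k$ one fixes the extra variables and gets a power saving. If the $A_i$ are intervals of length $H$, all the sums $a_1+\dots+a_k$ lie in an interval of length $kH$. Hence the same statement with an exponent less than $1/4$ would improve, by a power, Burgess's bound $p^{1/4+o(1)}$ \cite{Burgess} for a run of consecutive quadratic residues. In this sense long convolutions of arbitrary sets can be handled in the same range as intervals.

Fewer summands suffice if we only want to pass the square root by a fixed power.

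\begin{Th}\label{t:short}
Let $0<\eps\le1$ and $k\ge(\log p)^{1+\eps}$. If $|A_i|>p^{\frac12-\frac{\eps}{300}}$ for all $i$, then the sum (\ref{f:sum}) is
$$O_\eps\Big((\log p)^{-\eps/200}\prod_{i=1}^k|A_i|\Big)\,.$$
\end{Th}

It was noted in \cite{SV} that Theorem \ref{t:Hanson} remains true with $\zeta=\exp(-(\log p)^\alpha)$ for some $\alpha>0$, and the range of $K$ in \cite{SS} corresponds to $\alpha=1/5$. Our last result allows every $\alpha<1/2$.

\begin{Th}\label{t:ternary}
Let $\Lambda\ge\log p$ and $|A|,|B|,|C|\ge\sqrt p/\Lambda$. Then
$$\Big|\sum_{a\in A,\,b\in B,\,c\in C}\chi(a+b+c)\Big|\ll\frac{(\log\log p)^{3/2}\log\Lambda}{\sqrt{\log p}}\,|A||B||C|\,.$$
\end{Th}

A comparable range for three summands can presumably be derived from Raghavan's bounds \cite{Raghavan} in the Freiman--Ruzsa theorem. None of our proofs uses a theorem of Freiman type. We stress that our results fall short of the Paley graph conjecture. They give nothing new for two arbitrary sets, and in Theorems \ref{t:main} and \ref{t:short} the number of summands grows with $p$.

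Here is the idea of the main proof. A sum of $k$ independent random variables in $\F_p$ has entropy at most $\log p$, so it carries little information about one of its summands. Its distribution is therefore almost invariant under many differences of values of that summand. This principle comes from the theory of random walks on groups, see \cite{KV}, \cite{EK}, \cite{BDKY}. We use the resulting almost periods as Burgess shifts. Such a use of almost periods was contemplated at the end of \cite{SV}, and a related argument was carried out in \cite{SS}. A bounded sumset of the almost periods has doubling at most a small power of $p$. Its multiplicative energy is then almost minimal, by the argument of Elekes and Ruzsa \cite{ER} and the recent theorem of Lewko \cite{Lewko}. This is the source of the exponent $1/4$.

\section*{Definitions and notation}

For a subset $T$ of an abelian group and a positive integer $m$, we write $mT=T+\dots+T$ for the $m$--fold sumset and $m\cdot T=\{mt:t\in T\}$ for the dilate. The symbol $\E_{t\in T}$ denotes the average over $T$, and $\E_{j\le L}$ the average over $j=1,\dots,L$. We put $e(\theta)=e^{2\pi i\theta}$ and $\|f\|_q=(\sum_x|f(x)|^q)^{1/q}$. Logarithms are natural unless a base is shown. Implied constants are absolute, apart from the dependence indicated by subscripts.

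We use four known results. The first is \cite[Theorem 11.23]{IK}.

\begin{Th}[Weil]\label{t:Weil}
Let $\chi$ have order $d>1$. If $f\in\F_p[x]$ is monic, has $m$ distinct roots and is not a $d$--th power, then
$\abs{\sum_{u\in\F_p}\chi(f(u))}\le(m-1)\sqrt p$.
\end{Th}

The second is the Szemer\'edi--Trotter theorem for prime fields \cite{Lewko}.

\begin{Th}[Lewko]\label{t:Lewko}
The number of incidences between $m$ points and $n$ lines in $\F_p^2$ is
$$O\big((mn)^{2/3}+m+n+mn/p\big)\,.$$
\end{Th}

The remaining two are needed only for Theorem \ref{t:ternary}. The next statement is \cite[Theorem 2.29]{TV} combined with the Pl\"unnecke--Ruzsa inequalities.

\begin{Th}[Balog--Szemer\'edi--Gowers]\label{t:BSG}
Let $M\ge2$, and let $R,C,W\subset\F_p$ satisfy $|R|,|C|\le n$ and $|W|\le Mn$. Suppose that $b+c\in W$ for at least $n^2/M$ pairs $(b,c)\in R\times C$. Then there is $D\subset R$ with $|D|\ge M^{-O(1)}n$ and $|D+D|\le M^{O(1)}|D|$.
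\end{Th}

For the last one see \cite{CS} and \cite{Sanders}.

\begin{Lemma}[Croot--Sisask]\label{l:CS}
Let $0<\eta<1$, $q\ge2$, and let $D\subset\F_p$ be nonempty with $|D+D|\le K|D|$. Given $g:\F_p\to\mathbb C$, put $G(x)=\E_{b\in D}g(x+b)$. Then there is a subset $T$ of a translate of $D$ such that $|T|\ge(2K)^{-O(q/\eta^2)}|D|$ and
$$\|G(\cdot+t)-G\|_q\le\eta\|g\|_q\qquad\text{for all }t\in T-T\,.$$
\end{Lemma}

\section*{Some preliminary lemmas}

We start with the classical moment estimate, keeping track of the dependence on the order of the moment.

\begin{Lemma}\label{l:moment}
Let $I\subset\F_p$, let $|w_t|\le1$ for $t\in I$, and let $r$ be an integer with $1\le r\le|I|$. Then
$$\sum_{u\in\F_p}\Big|\E_{t\in I}w_t\chi(u+t)\Big|^{2r}\le p\Big(\frac{3r}{|I|}\Big)^r+2r\sqrt p\,.$$
\end{Lemma}
\begin{proof}
On expanding the power, each tuple $(t_1,\dots,t_{2r})\in I^{2r}$ gives the complete sum of $\chi(f(u))$, where
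$$f(u)=\prod_{i\le r}(u+t_i)\prod_{i>r}(u+t_i)^{p-2}\,.$$
If some value occurs in the tuple exactly once, then $f$ has a root of multiplicity $1$ or $p-2$. Neither number is divisible by the order of $\chi$, so Theorem \ref{t:Weil} bounds the sum by $2r\sqrt p$. Every other tuple takes at most $r$ values. There are at most $\binom{|I|}{r}r^{2r}\le(3r|I|)^r$ such tuples, and each contributes at most $p$.
\end{proof}

The next lemma is the argument of Elekes and Ruzsa \cite{ER}, run with Theorem \ref{t:Lewko}.

\begin{Lemma}\label{l:energy}
Let $Z\subset\F_p$ be nonempty with $|Z+Z|\le K|Z|$, and let $x\in\F_p$. The equation
$$\frac{x+s}{y}=\frac{x+s'}{y'}\,,\qquad s,s'\in Z,\quad y,y'\in Z\setminus\{0\}\,,$$
has $O\big(K^4|Z|^2\log p+K^6|Z|^4/p\big)$ solutions.
\end{Lemma}
\begin{proof}
For $V\subset\F_p$ let $\mathsf E(V)$ be the number of solutions of $v_1v_2=v_3v_4$ in nonzero elements of $V$. Our equation has at most $|Z|^2$ solutions with $x+s=0$. The other solutions satisfy $(x+s)/(x+s')=y/y'$, so by the Cauchy--Schwarz inequality there are at most $(\mathsf E(x+Z)\mathsf E(Z))^{1/2}$ of them. It is thus enough to bound $\mathsf E(V)$ when $V$ is a translate of $Z$.

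Put $U=V\cup(V+V)$, $P=U\times U$ and $m=|P|\le(2K|Z|)^2$. If $v_1v_2=v_3v_4\ne0$ and $v,v'\in V$, then
$$(v,v'),\qquad(v+v_1,v'+v_3),\qquad(v+v_4,v'+v_2)$$
are collinear points of $P$, and the first two are distinct. The three points determine all six variables. Writing $i(\ell)=|\ell\cap P|$ for a line $\ell$, we get
\begin{equation}\label{f:triples}
|Z|^2\,\mathsf E(V)\le\sum_{\ell\,:\,i(\ell)\ge2}i(\ell)^3\,.
\end{equation}

Let $t_0=C(1+m/p)$, where $C$ is a large absolute constant. Since $\sum_\ell i(\ell)(i(\ell)-1)\le m^2$, the lines with $i(\ell)<t_0$ contribute at most $2t_0m^2$ to (\ref{f:triples}). For $t\ge t_0$ let $n_t$ be the number of lines with $i(\ell)\ge t$. We apply Theorem \ref{t:Lewko} to these lines. The terms $n_t$ and $mn_t/p$ are absorbed by the choice of $t_0$, and we obtain
$$tn_t\ll(mn_t)^{2/3}+m\,,\qquad\text{so that}\qquad t^3n_t\ll m^2+mt^2\,.$$
No line contains more than $\sqrt m$ points of $P$. Summing over dyadic values of $t$, we see that the right side of (\ref{f:triples}) is $O(m^2\log p+m^3/p)$, which proves the lemma.
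\end{proof}

We can now prove a form of Burgess's estimate in which the set of shifts is arbitrary. All three theorems will be deduced from it.

\begin{Lemma}\label{l:Burgess}
Let $0<\delta\le1/4$, and let $Y\subset\F_p$ satisfy $|Y|\ge p^{1/4+\delta}$. There is a positive integer $h\le2^{4/\delta}$ such that the set $Z=hY$ has the following property. For every $x\in\F_p$, every function $\theta:Z\to\mathbb R$ and every integer $1\le L\le p^{\delta/20}$,
\begin{equation}\label{f:Burgess}
\E_{s,y\in Z}\Big|\E_{j\le L}\chi(x+s+jy)\,e(j\theta(y))\Big|\ll_\delta\Big(\frac{\log p}{L}\Big)^{\delta/16}.
\end{equation}
\end{Lemma}
\begin{proof}
All of the sumsets $Y,2Y,4Y,\dots$ have at most $p$ elements. Hence there is $h=2^i$ with $0\le i\le4/\delta$ for which $Z=hY$ satisfies $|Z+Z|\le p^{\delta/4}|Z|$. Also $|Z|\ge p^{1/4+\delta}$. Let $\nu(u)$ be the proportion of pairs $(s,y)\in Z^2$ with $y\ne0$ and $(x+s)/y=u$. By Lemma \ref{l:energy},
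\begin{equation}\label{f:collision}
\sum_u\nu(u)^2\ll p^{-1/2-\delta}\log p+p^{3\delta/2-1}\ll_\delta p^{-1/2-\delta/2}\,.
\end{equation}

Put $Q=L/(3\log p)$. We may assume that $Q\ge3$, since otherwise (\ref{f:Burgess}) is trivial. Let $\eta=2Q^{-\delta/16}$, and let $\mathcal B$ be the set of $u\in\F_p$ such that
$$\Big|\E_{j\le L}\chi(u+j)e(j\theta)\Big|>\eta\qquad\text{for some real }\theta\,.$$
Rounding $\theta$ to the nearest multiple of $1/(7L^2)$ changes this average by at most $\pi/(7L)\le\eta/2$. So for each $u\in\mathcal B$ the average exceeds $\eta/2$ in modulus at one of $7L^2$ fixed values of $\theta$.

Take $r=\lceil\log p/(2\log Q)\rceil$. Since $3\le Q\le\sqrt p$, we have
$$r\le\frac{\log p}{\log Q}\le\log p\le L\,,\qquad\Big(\frac{3r}L\Big)^r\le Q^{-r}\le p^{-1/2}\,,\qquad\Big(\frac2\eta\Big)^{2r}\le p^{\delta/8}\,.$$
Lemma \ref{l:moment} now gives
$$|\mathcal B|\le7L^2\,p^{\delta/8}\,(2r+1)\sqrt p\ll_\delta p^{1/2+\delta/4}\,.$$
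By (\ref{f:collision}) and the Cauchy--Schwarz inequality, $\sum_{u\in\mathcal B}\nu(u)\ll_\delta p^{-\delta/8}$.

If $y\ne0$ and $u=(x+s)/y$, then $\chi(x+s+jy)=\chi(y)\chi(u+j)$. Therefore the left side of (\ref{f:Burgess}) is at most
$$\eta+|Z|^{-1}+O_\delta(p^{-\delta/8})\ll_\delta\eta\,,$$
as required.
\end{proof}

The following lemma supplies the shifts. Note that it assumes nothing about the summands except their independence.

\begin{Lemma}\label{l:entropy}
Let $\xi_1,\dots,\xi_k$ be independent random elements of a finite abelian group $\Gamma$, and put $S=\xi_1+\dots+\xi_k$. There are an index $i$ and a set $\Xi\subset\Gamma$ with $\mathbb P(\xi_i\in\Xi)\ge1/2$ such that
$$\abs{\E\Psi(S+g)-\E\Psi(S)}\le6m\sqrt{\frac{\log|\Gamma|}{k}}$$
for all $m\ge1$, all $g\in m(\Xi-\Xi)$ and all $\Psi:\Gamma\to\mathbb C$ with $|\Psi|\le1$.
\end{Lemma}
\begin{proof}
Let $H$ denote Shannon entropy and $I$ mutual information. By independence and the subadditivity of conditional entropy,
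\begin{align*}
\sum_{i=1}^kI(S;\xi_i)&=\sum_{i=1}^k\big(H(\xi_i)-H(\xi_i\mid S)\big)\\
&\le H(\xi_1,\dots,\xi_k)-H(\xi_1,\dots,\xi_k\mid S)=H(S)\le\log|\Gamma|\,.
\end{align*}
Fix $i$ with $I(S;\xi_i)\le k^{-1}\log|\Gamma|$. Let $\mu$ and $\mu'$ be the distributions of $S$ and of $S-\xi_i$, and write $\tau_gf(x)=f(x-g)$. Given $\xi_i=\xi$, the distribution of $S$ is $\tau_\xi\mu'$. Thus $I(S;\xi_i)$ is the expectation of the relative entropy of $\tau_{\xi_i}\mu'$ with respect to $\mu$.

For any distribution $\lambda$, the inequality $\log t\le t-1$ gives
$$\sum_x\lambda(x)\log\frac{\lambda(x)}{\mu(x)}\ge2-2\sum_x\sqrt{\lambda(x)\mu(x)}=\big\|\sqrt\lambda-\sqrt\mu\big\|_2^2\,.$$
Put $\rho=(2k^{-1}\log|\Gamma|)^{1/2}$ and
$$\Xi=\big\{\xi\in\Gamma\,:\,\big\|\tau_\xi\sqrt{\mu'}-\sqrt\mu\big\|_2\le\rho\big\}\,.$$
By Markov's inequality, $\mathbb P(\xi_i\in\Xi)\ge1/2$.

Translations preserve the norm, so for $\xi,\xi'\in\Xi$ we have
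$$\big\|\tau_{\xi-\xi'}\sqrt\mu-\sqrt\mu\big\|_2\le\big\|\sqrt\mu-\tau_{\xi'}\sqrt{\mu'}\big\|_2+\big\|\tau_\xi\sqrt{\mu'}-\sqrt\mu\big\|_2\le2\rho\,.$$
It follows that $\|\tau_g\sqrt\mu-\sqrt\mu\|_2\le2m\rho$ for $g\in m(\Xi-\Xi)$. Finally, by the Cauchy--Schwarz inequality,
$$\|\tau_g\mu-\mu\|_1\le\big\|\tau_g\sqrt\mu-\sqrt\mu\big\|_2\,\big\|\tau_g\sqrt\mu+\sqrt\mu\big\|_2\le4m\rho\,,$$
and $4\sqrt2<6$.
\end{proof}

With fewer summands we cannot afford to write $jy$ as a sum of $j$ almost periods, and we use the binary expansion of $j$ instead. The next lemma is a variant of an argument from \cite{CRS} and \cite{SS}.

\begin{Lemma}\label{l:dilates}
Let $T\subset\F_p$ be nonempty with $|T-2\cdot T|\le K|T|$, and let $L\ge2$ be an integer. Put $l=\lfloor\log_2L\rfloor$. There is a set $Y$ with $|Y|\ge K^{-l}|T|$ such that, for every $h\ge1$,
$$s+jy\in h(l+2)(T-T)\qquad\text{whenever }s,y\in hY\text{ and }1\le j\le L\,.$$
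\end{Lemma}
\begin{proof}
The map $(t_0,\dots,t_l)\mapsto(t_1-2t_0,\dots,t_l-2t_{l-1})$ sends $T^{l+1}$ into a set of size at most $(K|T|)^l$. Choose a fibre with at least $K^{-l}|T|$ elements, and fix an element $(t_0^*,\dots,t_l^*)$ of it. Let $Y$ be the set of differences $t_0-t_0^*$ as $(t_0,\dots,t_l)$ runs over the fibre. An element of the fibre is determined by $t_0$, so $|Y|\ge K^{-l}|T|$. Moreover,
$$2^i(t_0-t_0^*)=t_i-t_i^*\in T-T\qquad(0\le i\le l)\,.$$
Writing $j$ in binary and using $0\in T-T$, we get $j\cdot Y\subset(l+1)(T-T)$ for $1\le j\le L$. The lemma follows.
\end{proof}

\section*{The proofs of the main results}

In each proof we may assume that $p$ is large in terms of the fixed parameters, since otherwise the claim follows from the trivial bound.

\begin{proof}[The proof of Theorem \ref{t:main}]
Put $\kappa=k^{-1}\log^3p$. We may assume that $\kappa\le1$. Let $\sigma$ be the sum in the theorem divided by $\prod|A_i|$.

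We first turn the weights into a second coordinate. Each $\alpha_i(a)$ is the mean of two complex numbers of modulus one, and each of these is within $\pi/p$ of a number $e(t/p)$ with $t\in\F_p$. Define a random element $\xi_i=(a,t)$ of $\Gamma=\F_p^2$ by choosing $a\in A_i$ uniformly and then choosing one of the two corresponding values of $t$ with equal probabilities. Take the $\xi_i$ independent, and put
$$S=\xi_1+\dots+\xi_k\,,\qquad\Psi(x,t)=\chi(x)e(t/p)\,.$$
Then
\begin{equation}\label{f:sigma}
\sigma=\E\Psi(S)+O(k/p)\,.
\end{equation}

Let $i$ and $\Xi$ be given by Lemma \ref{l:entropy}, and let $Y$ be the set of first coordinates of the elements of $\Xi-\Xi$. The first coordinate of $\xi_i$ is uniform on $A_i$, so
$$|Y|\ge|A_i|/2\ge p^{1/4+\delta/2}\,.$$
Let $Z=hY$ be the set provided by Lemma \ref{l:Burgess} with $\delta/2$ in place of $\delta$. For each $z\in Z$ choose an element $\hat z=(z,t(z))$ of $h(\Xi-\Xi)$. Put
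$$L=\lceil\kappa^{-1/4}\log p\rceil\,.$$
Since $k\le p^{\delta/20}$, we have $L\le p^{\delta/40}$.

For $s,y\in Z$ and $1\le j\le L$, the element $\hat s+j\hat y$ belongs to $2hL(\Xi-\Xi)$. Hence Lemma \ref{l:entropy} gives
$$\abs{\E\Psi(S+\hat s+j\hat y)-\E\Psi(S)}\ll hL\sqrt{\frac{\log p}k}\ll_\delta\kappa^{1/4}\,.$$
We average this over $s,y,j$. For a fixed value $(x,t)$ of $S$ we have
$$\Psi(S+\hat s+j\hat y)=e\Big(\frac{t+t(s)}p\Big)\,\chi(x+s+jy)\,e\Big(\frac{jt(y)}p\Big)\,,$$
and the first factor does not depend on $j$. Therefore
$$\abs{\E\Psi(S)}\le\max_{x\in\F_p}\ \E_{s,y\in Z}\Big|\E_{j\le L}\chi(x+s+jy)\,e\Big(\frac{jt(y)}p\Big)\Big|+O_\delta(\kappa^{1/4})\,.$$
By Lemma \ref{l:Burgess} the first term is $O_\delta((L^{-1}\log p)^{\delta/32})=O_\delta(\kappa^{\delta/128})$. Together with (\ref{f:sigma}) and the inequality $k/p\le\kappa$, this gives $\sigma\ll_\delta\kappa^{\delta/128}$.
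\end{proof}

\begin{proof}[The proof of Theorem \ref{t:short}]
Put $\gamma=\eps/300$. Let the $\xi_i$ be independent and uniform on the sets $A_i$, and let $S$ be their sum. We have to estimate $\E\chi(S)$. Take $\Xi$ from Lemma \ref{l:entropy} with $\Gamma=\F_p$, and define
$$T_0=\Xi-\Xi\,,\qquad T_{i+1}=T_i+T_i\,,\qquad J=\Big\lfloor\frac\eps4\log_2\log p\Big\rfloor\,.$$
The sets $T_i$ are symmetric and increasing, and $|T_0|\ge\frac12p^{1/2-\gamma}$. By Lemma \ref{l:entropy},
\begin{equation}\label{f:periods}
\abs{\E\chi(S+g)-\E\chi(S)}\ll m(\log p)^{-\eps/4}\qquad\text{for }g\in mT_{J+2}\,.
\end{equation}

Suppose first that $|T_{J+2}|\ge p^{1/2+\gamma}$. By H\"older's inequality and Lemma \ref{l:moment} with $r=2$, for every $x$ we have
$$\E_{s\in T_{J+2}}\Big|\E_{t\in T_0}\chi(x+s+t)\Big|\le\Big(\frac{36p|T_0|^{-2}+4\sqrt p}{|T_{J+2}|}\Big)^{1/4}\ll p^{-\gamma/4}\,.$$
Averaging (\ref{f:periods}) over $g=s+t$ proves the theorem in this case.

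Now suppose that $|T_{J+2}|<p^{1/2+\gamma}$. Then
$$\prod_{i=0}^{J-1}\frac{|T_{i+2}|}{|T_i|}=\frac{|T_J||T_{J+1}|}{|T_0||T_1|}\le(2p^{2\gamma})^2\,.$$
So for some $i<J$ the set $T=T_i$ satisfies
$$|T-2\cdot T|\le|T_{i+2}|\le K|T|\,,\qquad\text{where }K=(2p^{2\gamma})^{2/J}\,.$$
Apply Lemma \ref{l:dilates} with $L=\lfloor\log^2p\rfloor$. Here $l\le2\log_2\log p\le10J/\eps$, so that $K^l\ll_\eps p^{40\gamma/\eps}=p^{2/15}$. Since $\frac12-\frac1{300}-\frac2{15}>\frac13$, the resulting set $Y$ has more than $p^{1/3}$ elements.

Let $Z=hY$ be given by Lemma \ref{l:Burgess} with $\delta=1/12$. For $s,y\in Z$ and $1\le j\le L$ we have $s+jy\in h(l+2)T_{J+2}$. Averaging (\ref{f:periods}) over these elements and using (\ref{f:Burgess}) with $\theta=0$, we obtain
$$\abs{\E\chi(S)}\ll(\log p)^{-\eps/4}\log\log p+(\log p)^{-1/192}\ll_\eps(\log p)^{-\eps/200}\,.\qedhere$$
\end{proof}

For three summands Lemma \ref{l:entropy} gives nothing, and we take the almost periods from the Croot--Sisask lemma, as in \cite{SV}. The reduction to small doubling follows \cite{Hanson}.

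\begin{proof}[The proof of Theorem \ref{t:ternary}]
Put
$$\eps=C_0\,\frac{(\log\log p)^{3/2}\log\Lambda}{\sqrt{\log p}}\,,$$
where $C_0$ is a large absolute constant. Suppose that the modulus of the sum is at least $\eps|A||B||C|$. Then $\eps\le1$, and so $\log\Lambda\le\sqrt{\log p}$. Note also that $\eps\ge(\log p)^{-1/2}\ge1/\Lambda$. By averaging over subsets, we may assume that $A$, $B$ and $C$ all have exactly $n=\lceil\sqrt p/\Lambda\rceil$ elements.

Let $F(x)=\E_{a\in A}\chi(x+a)$ and $W=\{x:|F(x)|>\eps/8\}$. Lemma \ref{l:moment} gives $\|F\|_4^4\ll\sqrt p$, whence
\begin{equation}\label{f:W}
|W|\ll\eps^{-4}\sqrt p\le\Lambda^5n\,.
\end{equation}
Let $g$ be equal to $F$ on $W$ and to zero elsewhere. Then $|F-g|\le\eps/8$ everywhere, and
$$\Big|\E_{b\in B,\,c\in C}g(b+c)\Big|\ge7\eps/8\,.$$

Start with $R=B$. As long as at least $\eps n^2/8$ pairs $(b,c)\in R\times C$ have $b+c\in W$, remove from $R$ the subset given by Theorem \ref{t:BSG}, with $M=\Lambda^{O(1)}$. The final set $R$ contributes at most $\eps/8$ to the last average. Hence one of the removed sets $D$ satisfies
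$$|D|\ge\Lambda^{-O(1)}n\,,\qquad|D+D|\le\Lambda^{O(1)}|D|\,,\qquad|w|\ge3\eps/4\,,$$
where $w=\E_{b\in D,\,c\in C}g(b+c)$.

Apply Lemma \ref{l:CS} to $D$ and $g$ with $q=\log\Lambda$ and $\eta=c_1\eps/\log\log p$. Here $c_1>0$ is a small absolute constant, chosen before $C_0$. Let $T$ and $G$ be as in that lemma. By (\ref{f:W}) we have $\|g\|_q\ll n^{1/q}$. So for $t\in m(T-T)$, H\"older's inequality gives
$$\E_{c\in C}|G(c+t)-G(c)|\le n^{-1/q}\,m\eta\,\|g\|_q\ll m\eta\,.$$
Consequently,
\begin{equation}\label{f:stable}
\Big|\E_{a\in A,\,b\in D,\,c\in C}\chi(a+b+c+t)-w\Big|\le\frac\eps8+O(m\eta)\qquad\text{for }t\in m(T-T)\,.
\end{equation}

By the Pl\"unnecke--Ruzsa inequalities,
$$|T-2\cdot T|\le|D-D-D|\le\Lambda^{O(1)}|D|\le\exp\big(O(\eta^{-2}\log^2\Lambda)\big)|T|\,.$$
Apply Lemma \ref{l:dilates} with $L=\lfloor(\log p)^{200}\rfloor$, so that $l\ll\log\log p$. We get a set $Y$ with
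$$|Y|\ge\sqrt p\,\exp\big(-O(c_1^{-2}\eps^{-2}(\log\log p)^3\log^2\Lambda)\big)\ge p^{1/3}\,,$$
provided that $C_0$ is large in terms of $c_1$.

Let $Z=hY$ be given by Lemma \ref{l:Burgess} with $\delta=1/12$. For $t=s+jy$ with $s,y\in Z$ and $1\le j\le L$, we can use (\ref{f:stable}) with $m=h(l+2)\ll\log\log p$. If $c_1$ is small enough, the right side of (\ref{f:stable}) is then at most $\eps/4$. Averaging over $s,y,j$ and applying (\ref{f:Burgess}) with $x=a+b+c$ and $\theta=0$, we find that
$$\frac\eps2\le|w|-\frac\eps4\ll\Big(\frac{\log p}L\Big)^{1/192}\ll\frac1{\log p}\,.$$
This contradicts the inequality $\eps\ge(\log p)^{-1/2}$.
\end{proof}

\bigskip

We close with a comment on the limits of the method. Lemma \ref{l:Burgess} needs arithmetic progressions longer than $\log p$. A generalized arithmetic progression with bounded sides and dimension of order $\log p$ need not contain any, and the same is true of its bounded sumsets. For this reason we expect that a different idea is required to treat sets of size $p^{1/2-c}$ with a bounded number of summands.

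\begin{thebibliography}{99}

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015), 2332--2373.

\bibitem{Burgess} D. A. Burgess, \emph{On character sums and primitive roots}, Proc. London Math. Soc. (3) 12 (1962), 179--192.

\bibitem{Chang} M.-C. Chang, \emph{On a question of Davenport and Lewis and new character sum bounds in finite fields}, Duke Math. J. 145 (2008), 409--442.

\bibitem{Cochrane} A. Cochrane, \emph{Breaking the square-root barrier for Paley cliques and bilinear character sums}, arXiv:2612.36673.

\bibitem{CRS} E. Croot, I. Z. Ruzsa, T. Schoen, \emph{Arithmetic progressions in sparse sumsets}, in: Combinatorial Number Theory, de Gruyter, 2007, 157--164.

\bibitem{CS} E. Croot, O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010), 1367--1396.

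\bibitem{ER} G. Elekes, I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. 40 (2003), 301--308.

\bibitem{EK} A. Erschler, A. Karlsson, \emph{Homomorphisms to $\mathbb R$ constructed from random walks}, Ann. Inst. Fourier 60 (2010), 2095--2113.

\bibitem{Hanson} B. Hanson, \emph{Estimates for character sums with various convolutions}, Acta Arith. 179 (2017), 133--146.

\bibitem{HP} B. Hanson, G. Petridis, \emph{Refined estimates concerning sumsets contained in the roots of unity}, Proc. London Math. Soc. (3) 122 (2021), 353--358.

\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{KV} V. A. Kaimanovich, A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{Kar} A. A. Karatsuba, \emph{Arithmetic problems in the theory of Dirichlet characters}, Russian Math. Surveys 63 (2008), 641--690.

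\bibitem{Lewko} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{Raghavan} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, preprint, 2025.

\bibitem{Sanders} T. Sanders, \emph{The structure theory of set addition revisited}, Bull. Amer. Math. Soc. 50 (2013), 93--127.

\bibitem{SS} T. Schoen, I. D. Shkredov, \emph{Character sums estimates and an application to a problem of Balog}, arXiv:2004.01885.

\bibitem{SV} I. D. Shkredov, A. S. Volostnov, \emph{Sums of multiplicative characters with additive convolutions}, arXiv:1606.00358.

\bibitem{TV} T. Tao, V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{Volostnov} A. S. Volostnov, \emph{On some double sums with multiplicative characters}, arXiv:1712.09355.

\end{thebibliography}

\end{document}
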